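\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amsthm,amssymb,algorithm,algpseudocode,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sd}{\mathcal{S}_d}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\PT}{\mathcal{P}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\emn}[1]{\|#1\|_{\mathrm{em}}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Schur Maximum Likelihood and Universal Estimation\\ of Unitarily Invariant Properties of Quantum States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
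The von Neumann entropy of a quantum state, its distance from the maximally mixed state and its distance from low rank all depend only on its spectrum. The empirical Young diagram estimates all such properties at once, but it is now known to use more copies than necessary. We show that another single estimator is optimal for all of them simultaneously, up to constant factors and down to inverse polynomial accuracy.

Our estimator applies weak Schur sampling to $N$ copies and outputs a spectrum $q$ in nearly linear classical time. Let $f$ be any function of the spectrum, with modulus of continuity $\omega_f$. If some algorithm estimates $f$ within $\epsilon$ with probability $2/3$ from $N/C$ copies, then $f(q)$ has error at most $2\epsilon+2\omega_f(N^{-c})$, except with probability $\exp(-N^{1-\gamma})$. Here $\gamma>0$ is arbitrarily small, and $C,c>0$ depend only on $\gamma$. The property need not be additive, and its copy complexity need not be known. The same guarantee holds for every approximate maximizer of the Schur polynomial, which is the quantum counterpart of profile maximum likelihood.
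\end{abstract}

\section{Introduction}

Given copies of an unknown $d$-dimensional quantum state $\rho$, one often wants only a quantity that does not depend on the choice of basis. Such a \emph{unitarily invariant property} is a function of the spectrum of $\rho$. Examples are the von Neumann entropy, the distance to any unitarily invariant set of states, and the spectrum itself.

One measurement, weak Schur sampling, is optimal for all of these problems. On $N$ copies it returns a Young diagram $\lambda$ with $N$ boxes, and the question is how to use $\lambda$. The standard answer is to treat $\lambda/N$ as the spectrum \cite{ARS88,KW01}. This needs $\Theta(d^2)$ copies for constant accuracy \cite{OW16,OW21}. Recent work shows that it is not optimal \cite{PSTW26}, and determines the worst-case copy complexity of learning the spectrum \cite{BST26}. Worst-case optimality for the spectrum does not imply optimality for an easier property. This leaves the question of whether \emph{one} estimator can be optimal for every property.

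For symmetric properties of classical distributions, the corresponding question led to profile maximum likelihood (PML) \cite{OSVZ04}. Acharya, Das, Orlitsky and Suresh \cite{ADOS17} proved that the PML plug-in estimator is optimal for several basic properties. Charikar, Shiragur and Sidford \cite{CSS19} made it efficient. They restrict probabilities to a few levels, relax the number of elements on each level to a real variable, solve a convex program, and round.

We use this approach to answer the quantum question. We give a linear program over eigenvalue multiplicities that relaxes the set of spectra of high likelihood. We then show that, after a small perturbation, no algorithm with a constant factor fewer copies can tell a rounded solution from the true spectrum. It follows that both our algorithm and maximum likelihood are optimal for every property that is stable under this perturbation. As in \cite{CSS19}, the guarantee stops at an inverse polynomial accuracy.

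\subsection{Overview of approach}

The likelihood of a spectrum $p$ is proportional to the Schur polynomial $s_\lambda(p)$. In \cite{CSS19} the likelihood is approximated by a single product of multinomial terms, which has a log-concave extension. We know of no such form for $s_\lambda$, so we relax the set of near-maximizers rather than the objective. From $\lambda$ we compute a rational function $W_\lambda$. We prove that every $p$ under which $\lambda$ has probability at least $\exp(-3N^{1-\gamma})$ satisfies
\[
W_\lambda(z)+\sum_i\frac{p_i}{W_\lambda(z)-\sqrt N p_i}\approx z
\]
for $z$ not too close to the real axis. With the eigenvalues confined to a geometric grid, these conditions are linear in the multiplicities.

The conditions determine the sum $\sum_i p_i/(w-\sqrt Np_i)$ at points $w$ where $\Phi(w)=\sum_i p_i/|w-\sqrt Np_i|^2$ is at most $1/2$. We must show that the remaining information is inaccessible. Consider an experiment with $N/B$ copies, and append one more eigenvalue $x/\sqrt N$ to the state. We prove that the acceptance probability of any test, continued analytically to complex $x$, is $O(N)$ wherever $\Phi(x)\ge 1/B$.

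For a large constant $B$ these two regions overlap widely. A contour integral in the overlap produces a small correction, after which two solutions have the same effect on every such analytic function. We then move from one corrected solution to the other through random spectra, and no test detects the change.

\subsection{Related work}

O'Donnell and Wright \cite{OW16,OW21} analyzed the empirical Young diagram and several testing problems, and Acharya, Issa, Shende and Wagner \cite{AISW20} studied entropy estimation. Estimators based on moment matching were developed in \cite{PTTW25,PSTW26}, and Bakshi, Singh and Tan \cite{BST26} obtained the optimal worst-case bound for the spectrum. Nearly quadratic lower bounds are due to Fanizza, O'Donnell and Wadhwa \cite{FOW26} and to Wang \cite{Wan26}, whose framework covers a range of problems. These works establish rates, whereas we compare one estimator directly with every competitor. To our knowledge, no estimator was known to be optimal for all Lipschitz properties, and maximum likelihood was not known to improve on the empirical Young diagram.

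Classically, PML is known to be optimal for the sorted distribution and for classes of additive properties \cite{HO19,HS21}. Other universal estimators appear in \cite{VV11a,HJW18}. The argument of \cite{ADOS17} requires a competitor whose failure probability is already extremely small. We use its counting step, but our competitor may fail with probability $1/3$. The idea of converting the failure of a canonical estimator into a lower bound appears in \cite{Val11,VV11b,PW19}, and our random spectra follow the moment-matching priors of \cite{WY16}.

The function $W_\lambda$ is the reciprocal Cauchy transform of Kerov's transition measure \cite{Ker93}. The equation above is a quantitative form of Biane's limit shape theorem \cite{Bia01}, and $\Phi$ comes from his work on free convolution \cite{Bia97}. El Karoui \cite{ElK08} inverted the analogous equation for covariance matrices by linear programming. Our characteristic polynomial identities are discrete relatives of those in \cite{BH00,BK04}. The likelihood ratio of one spike on a flat background was studied in \cite{OMH13}; we need an arbitrary background. All the versions used here are proved below.

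\subsection{Paper organization}

Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:results} states the results. Section~\ref{sec:relax} develops the relaxation and the algorithm. Section~\ref{sec:conf} shows that its solutions cannot be told apart, and Section~\ref{sec:final} deduces the theorems. Two lemmas that rest on exact formulas are proved in the appendices.

\section{Preliminaries}\label{sec:prelim}

Let $\Sd$ be the set of nonincreasing probability vectors of length $d$. Nonnegative vectors are always sorted and padded with zeros as needed, and $|v|=\sum_i v_i$. Weak Schur sampling on $N$ copies of a state with spectrum $p$ returns a partition $\lambda$ of $N$ with probability
\[
\SW^N_p(\lambda)=\dim(\lambda)\,s_\lambda(p),
\]
where $\dim(\lambda)$ counts standard tableaux. The measurement has efficient circuits \cite{CHW07}. We use three standard facts; see \cite{OW16,OW21} for the first two.
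\begin{itemize}
\item[(F1)] For Haar-random $U$, we have $\E\,(U\rho U^\dagger)^{\otimes N}=\sum_\lambda \SW^N_p(\lambda)\,\Pi_\lambda/\operatorname{tr}\Pi_\lambda$. The sum is over partitions with at most $d$ rows, and the $\Pi_\lambda$ are fixed projectors.
\item[(F2)] $\SW_p^N$ is the law of the RSK shape of $N$ independent letters drawn from $p$. By Greene's theorem, $\lambda_1+\dots+\lambda_k$ is the largest size of a union of $k$ weakly increasing subsequences. It therefore changes by at most one when a letter is changed or appended.
\item[(F3)] There are at most $e^{3\sqrt N}$ partitions of $N$ \cite{HR18}.
\end{itemize}
For a finite vector $a$, possibly complex, put
\[
P_a(\lambda)=e^{-\sum_i a_i}\,s_\lambda(a)\,\dim(\lambda)/|\lambda|!\,.
\]
For $a\ge0$ this is weak Schur sampling on $\Poi(|a|)$ copies of a state with spectrum $a/|a|$.

\begin{defn}[Schur maximum likelihood]
A spectrum $q\in\Sd$ is a \emph{$\beta$-approximate Schur maximum likelihood (SML) spectrum} for $\lambda$ if $s_\lambda(q)\ge\beta\max_{p\in\Sd}s_\lambda(p)$.
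\end{defn}

\begin{defn}[Property]
A \emph{property} is a map $f$ from $\Sd$ to a metric space. Its modulus of continuity is $\omega_f(\delta)=\sup\{\dist(f(p),f(q)):\|p-q\|_1\le\delta\}$. Its \emph{copy complexity} $n_f(\epsilon)$ is the least number of copies from which some algorithm estimates $f$ within $\epsilon$, with probability at least $2/3$, on every $d$-dimensional state. Arbitrary measurements and computation are allowed.
\end{defn}

\begin{defn}[Confusable spectra]
Spectra $p,q\in\Sd$ are \emph{$(n,\delta)$-confusable} if no test on $n$ copies of a $d$-dimensional state does both of the following: accept with probability at least $2/3$ whenever the spectrum is within $\ell_1$ distance $\delta$ of $p$, and reject with probability at least $2/3$ whenever it is within $\ell_1$ distance $\delta$ of $q$.
\end{defn}

\subsection{Representation of a spectrum}

Fix $\gamma\in(0,1/2)$. Implied constants depend only on $\gamma$, and $N$ is large in terms of $\gamma$. Set
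\[
\kappa=N^{-\gamma/50},\qquad \theta=\kappa^{1/20},\qquad X=\theta^{-2},\qquad \psi(x)=\max(0,1-x/X),\qquad \br z=1+|z|.
\]
All measures are finitely supported on $(0,\infty)$. We represent a nonnegative vector $v$ by the measure $\sigma_v=\sum_{i:v_i>0} v_i\,\delta_{\sqrt N v_i}$. For a signed measure $\xi$ define
\[
G_\xi(w)=\int\frac{d\xi(x)}{w-x},\qquad K_\xi(w)=w+G_\xi(w),\qquad \Phi_\xi(w)=\int\frac{d\xi(x)}{|w-x|^2}.
\]
Direct calculation gives
\begin{equation}\label{eq:K}
\Im K_\xi(w)=(1-\Phi_\xi(w))\Im w,\qquad
\frac{K_\xi(w)-K_\xi(w')}{w-w'}=1-\int\frac{d\xi(x)}{(w-x)(w'-x)}.
\end{equation}
Let $M_\xi(s)=\sqrt N\int_{x>s}d\xi(x)/x$, so that $M_{\sigma_v}(s)$ counts the entries of $v$ above $s/\sqrt N$. Define the earthmover norm
\[
\emn{\xi}=\frac1{\sqrt N}\int_0^\infty|M_\xi(s)|\,ds=\sup_\varphi\int\frac{\varphi(x)}x\,d\xi(x),
\]
where $\varphi$ ranges over $1$-Lipschitz functions with $\varphi(0)=0$. Then $|\int d\xi|\le\emn\xi\le\int d|\xi|$ and $\emn{\sigma_v-\sigma_{v'}}=\|v-v'\|_1$.

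\section{Results}\label{sec:results}

In this section $c=\gamma/4000$, and $C$ is a sufficiently large constant depending only on $\gamma$. The statements hold for all $d$, all $N\ge C$ and all $p\in\Sd$, with $\lambda\sim\SW_p^N$. Our main theorem does not refer to any property.

\begin{theorem}[Efficient universal spectrum estimation]\label{thm:alg}
There is a deterministic algorithm that, given $d$ and $\lambda$, outputs $q\in\Sd$ as a list of values and multiplicities in time $\widetilde O(N)$. With probability at least $1-\exp(-N^{1-\gamma})$, the spectra $p$ and $q$ are $(\lfloor N/C\rfloor,N^{-c})$-confusable.
\end{theorem}

Maximum likelihood has the same guarantee, even when it is computed very roughly.

\begin{theorem}[Approximate SML is universal]\label{thm:ml}
With probability at least $1-\exp(-N^{1-\gamma})$, every $\exp(-N^{1-\gamma})$-approximate SML spectrum $q$ for $\lambda$ is $(\lfloor N/C\rfloor,N^{-c})$-confusable with $p$.
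\end{theorem}

Either spectrum can be plugged into any property.

\begin{cor}[Universal plug-in estimator]\label{cor:univ}
Let $q$ be as in either theorem. With probability at least $1-\exp(-N^{1-\gamma})$, simultaneously for all properties $f$ and all $\epsilon$ with $n_f(\epsilon)\le N/C$,
\[
\dist(f(p),f(q))\le 2\epsilon+2\omega_f(N^{-c}).
\]
\end{cor}

For a $1$-Lipschitz property and $\epsilon\ge N^{-c}$, the error is thus at most $4\epsilon$ once $N\ge C\,n_f(\epsilon)$. This covers the spectrum itself and the trace distance to any unitarily invariant set of states. The von Neumann entropy has $\omega_f(\delta)\le\delta\log(d/\delta)$ for $\delta\le1/2$, so it is covered when $\epsilon\ge N^{-c}\log(dN)$.

The corollary also raises the success probability for all these problems from $2/3$ to $1-\exp(-N^{1-\gamma})$, losing only constant factors in copies and accuracy. Repetition would multiply the number of copies by the logarithm of the inverse failure probability.

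We have not optimized $c$. We make no claim at accuracies below $N^{-c}$, or for testing problems without tolerance.

\section{Convex Relaxation of Schur Maximum Likelihood}\label{sec:relax}

We first replace high likelihood by linear conditions. We then discretize the eigenvalues, identify what the conditions determine, and round.

\subsection{Likelihood linearization}

For a partition $\lambda$ with at most $r$ rows, write $u=\sqrt Nz$ and define
\[
W_\lambda(z)=\frac{u+r}{\sqrt N}\prod_{j=1}^r\frac{u-\lambda_j+j-1}{u-\lambda_j+j}.
\]
This does not depend on $r$. Its zeros and poles are real and interlace, and $W_\lambda(z)=z+O(1)$ at infinity. Its residues are therefore negative, and $\Im W_\lambda(z)\ge\Im z$ when $\Im z>0$. Let
\[
\Gamma=\{z:\ \Im z\ge\kappa\br z/4,\ |z|\le N\}.
\]
Call $p\in\Sd$ \emph{likely} for $\lambda$ if $\SW_p^N(\lambda)\ge\exp(-3N^{1-\gamma})$.

\begin{lemma}[Linearization lemma]\label{lem:lin}
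If $p$ is likely for $\lambda$, then for every $z\in\Gamma$,
\[
|K_{\sigma_p}(W_\lambda(z))-z|\le\kappa^4/\br z\qquad\text{and}\qquad |W_\lambda(z)|=O(\br z/\kappa).
\]
\end{lemma}
\begin{proof}
See Appendix~\ref{app:lin}.
\end{proof}

Fix a set $Z\subset\Gamma$ of $O(\kappa^{-6}\log N)$ points such that each $z\in\Gamma$ is within $\kappa^3\br z$ of $Z$. A square grid in each dyadic range of $\br z$ suffices.

\begin{defn}[Fitting measure]
A probability measure $\nu$ on $(0,2\sqrt N]$ \emph{fits} $\lambda$ if
\[
\int\frac{d\nu(x)}x\le\frac d{\sqrt N}\qquad\text{and}\qquad |K_\nu(W_\lambda(z))-z|\le\frac{\kappa^3}{\br z}\quad\text{for all }z\in Z.
\]
\end{defn}

These conditions are convex in $\nu$. By Lemma~\ref{lem:lin}, $\sigma_p$ satisfies them whenever $p$ is likely.

\subsection{Eigenvalue discretization}

Fix levels $\kappa^7/2\le\zeta_1<\dots<\zeta_b\le2\sqrt N$ such that every $x\in(0,\sqrt N]$ has a level in $[x,x+\kappa^7(1+x)]$. Spacing the numbers $1+\zeta_j$ roughly geometrically gives $b=O(\kappa^{-7}\log N)$. The levels and the points of $Z$ can be taken to have $O(\log N)$ bits.

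\begin{lemma}[Discretization lemma]\label{lem:disc}
If some $p\in\Sd$ is likely for $\lambda$, there is a probability measure $\nu$ on the levels with $\int d\nu/x\le d/\sqrt N$ and $|K_\nu(W_\lambda(z))-z|=O(\kappa^4/\br z)$ for all $z\in Z$.
\end{lemma}
\begin{proof}
Move each atom $x$ of $\sigma_p$ up to the next level $x'$, keeping its mass. This does not increase $\int d\sigma_p/x\le d/\sqrt N$. Let $w=W_\lambda(z)$. Since $1+x\le\br w+|w-x|$,
\[
\left|\frac1{w-x}-\frac1{w-x'}\right|\le\frac{\kappa^7(1+x)}{|w-x||w-x'|}\le\kappa^7\left(\frac{\br w}{(\Im z)^2}+\frac1{\Im z}\right)=O\!\left(\frac{\kappa^4}{\br z}\right).
\]
Add this error to the one in Lemma~\ref{lem:lin}.
\end{proof}

\subsection{Comparison of feasible solutions}

In this subsection $\sigma$ and $\nu$ fit the same $\lambda$. Write $\Delta=\sigma-\nu$ and $\Phi=\min(\Phi_\sigma,\Phi_\nu)$.

\begin{lemma}[Comparison lemma]\label{lem:comp}
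If $|\Im w|\ge\kappa\br w$, $|w|\le N/2$ and $\Phi(w)\le1/2$, then $|G_\Delta(w)|=O(\kappa/\br w)$.
\end{lemma}
\begin{proof}
By symmetry assume $\Im w>0$ and $\Phi_\sigma(w)\le1/2$. Put $z_0=K_\sigma(w)$. Cauchy--Schwarz gives $|z_0-w|\le1$, and \eqref{eq:K} gives $\Im z_0\ge\Im w/2$. Hence $z_0\in\Gamma$. Choose $z\in Z$ within $\kappa^3\br{z_0}$ of $z_0$, and let $w'=W_\lambda(z)$. Then $\br z=\Theta(\br w)$ and
\[
|K_\sigma(w')-K_\sigma(w)|\le3\kappa^3\br w .
\]
In particular $\Im K_\sigma(w')>0$, so $\Phi_\sigma(w')<1$. The integral in \eqref{eq:K} then has modulus at most $\sqrt{\Phi_\sigma(w)\Phi_\sigma(w')}\le1/\sqrt2$, and so $|w-w'|=O(\kappa^3\br w)$. Both measures fit $\lambda$, which gives $|G_\Delta(w')|\le2\kappa^3/\br z$. Finally,
\[
|G_\Delta(w)-G_\Delta(w')|\le\frac{2|w-w'|}{\Im w\,\Im w'}=O(\kappa/\br w).\qedhere
\]
\end{proof}

It follows that the two measures nearly agree on large eigenvalues.

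\begin{lemma}[Large eigenvalue lemma]\label{lem:large}
For $\theta\le\alpha\le1/4$ we have $\emn{\min(1,\alpha^2x)\,\Delta}=O(\alpha\log N)$. In particular, $\emn{(1-\psi)\Delta}=O(\theta\log N)$.
\end{lemma}
\begin{proof}
Let $\varphi$ be $1$-Lipschitz with $\varphi(0)=0$, and put $u(x)=\min(1,\alpha^2x)\varphi(x)/x$. Then $|u(x)|\le\min(1,\alpha^2x)$, and $|u'(x)|\le3/x$ almost everywhere. With $I=[2/\alpha,4\sqrt N]$, define
\[
\tilde u(x)=\int_I u(y)\,k(x,y)\,dy,\qquad k(x,y)=\frac1\pi\cdot\frac{\alpha y}{(y-x)^2+\alpha^2y^2}.
\]
For $y\in I$ we have $\Phi(y+i\alpha y)\le(\alpha y)^{-2}\le1/4$. Lemma~\ref{lem:comp} therefore gives
\[
\Big|\int\tilde u\,d\Delta\Big|\le\frac1\pi\int_I|G_\Delta(y+i\alpha y)|\,dy=O(\kappa\log N).
\]
It remains to show that $|\tilde u(x)-u(x)|=O(\alpha\log N)$ on $(0,2\sqrt N]$.

For $y\notin[x/2,2x]$ we have $k(x,y)=O(\alpha/y)$, so these $y$ contribute $O(\alpha\log N)$. On $[x/2,2x]$ substitute $s=y/x$ and $t=(s-1)/(\alpha s)$. Then $t$ ranges over $[-1/\alpha,1/(2\alpha)]$, and $k\,dy=s\,dt/(\pi(1+t^2))$. If $x<4/\alpha$, then $|u|\le8\alpha$ on $(0,2x]$ and the bound follows. Otherwise $[x/2,2x]\subset I$. Since $|s\,u(sx)-u(x)|=O(|s-1|)=O(\alpha|t|)$, this interval contributes $u(x)+O(\alpha\log(1/\alpha))$.
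\end{proof}

\subsection{Algorithm and runtime analysis}

Let $m_j\ge0$ be a real variable for the number of eigenvalues equal to $\zeta_j/\sqrt N$. The corresponding measure is $\nu_m=\sum_j m_j(\zeta_j/\sqrt N)\,\delta_{\zeta_j}$.

\begin{algorithm}[H]
\caption{Universal spectrum estimator}\label{alg:main}
\begin{algorithmic}[1]
\State Compute $W_\lambda(z)$ for all $z\in Z$.
\State Find $m\ge0$ with $\sum_jm_j\le d$ and $\sum_jm_j\zeta_j=\sqrt N$ such that, for all $z\in Z$, the real and imaginary parts of $K_{\nu_m}(W_\lambda(z))-z$ have absolute value at most $\kappa^3/(2\br z)$. If there is none, return $(1,0,\dots,0)$.
\State Round the tail sums: $R_j=\lfloor\frac12+\sum_{l\ge j}m_l\rfloor$ for $1\le j\le b+1$.
\State Let $v$ have $R_j-R_{j+1}$ entries equal to $\zeta_j/\sqrt N$, for each $j\le b$.
\State \textbf{return} $q=v/|v|$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Rounding lemma]\label{lem:round}
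Algorithm~\ref{alg:main} runs in time $\widetilde O(N)$ and returns $q\in\Sd$. If some $p\in\Sd$ is likely for $\lambda$, then Step~2 finds a solution, $\nu_m$ fits $\lambda$, and $\emn{\sigma_q-\nu_m}\le\theta^{1/3}$.
\end{lemma}
\begin{proof}
Equal rows telescope in the product defining $W_\lambda$, leaving $O(\sqrt N)$ factors. Step~2 is a linear program with $\widetilde O(N^{0.07})$ variables and constraints. The constraint $\sum_jm_j\le d$ is redundant when $d\ge N$. We compute the coefficients to $O(\log N)$ bits, so that each residual changes by at most $N^{-3}$. A standard polynomial-time interior point method then runs within the stated time. Since $1\le R_1\le d$, the output is in $\Sd$.

Suppose $p$ is likely. Lemma~\ref{lem:disc} shows that the program is feasible, and every solution $\nu=\nu_m$ fits $\lambda$. Both statements have room for the error $N^{-3}$. The function $M_{\sigma_v}$ is $M_\nu$ rounded to a nearest integer, and $M_{\sigma_p}$ is integer valued. Hence
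\[
|M_{\sigma_v}-M_\nu|\le\min\big(1/2,\ |M_{\sigma_p}-M_\nu|\big).
\]
Use the first bound for $s\le X$ and the second for $s>X$. By Lemma~\ref{lem:large},
\[
\emn{\sigma_v-\nu}\le X/\sqrt N+\emn{(1-\psi)(\sigma_p-\nu)}=O(\theta\log N).
\]
Finally, $\|q-v\|_1=\big||v|-1\big|\le\emn{\sigma_v-\nu}$.
\end{proof}

\section{Confusability of Feasible Solutions}\label{sec:conf}

Again let $\sigma$ and $\nu$ fit the same $\lambda$, with $\Delta=\sigma-\nu$ and $\Phi=\min(\Phi_\sigma,\Phi_\nu)$. The two measures may be far apart on small eigenvalues. We show that an experiment with fewer copies cannot exploit this.

\subsection{Adding one eigenvalue}

Let $T$ map partitions to $[0,1]$, and let $a\ge0$. The function $x\mapsto\sum_\mu T(\mu)P_{(x,a)}(\mu)$ is entire, because $|s_\mu(x,a)|\le s_\mu(|x|,a)$. That inequality gives only the exponential bound $e^{|x|-\Re x}$. The next lemma gives a polynomial bound near the entries of $a$.

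\begin{lemma}[Continuation lemma]\label{lem:cont}
Let $a$ be a vector of positive numbers, of any length, with $|a|\le N$. If $x\in\mathbb C$ satisfies $\sum_i a_i/|x-a_i|^2\ge1$, then $|\sum_\mu T(\mu)P_{(x,a)}(\mu)|=O(N)$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:cont}.
\end{proof}

\subsection{Correction measure}

Let $h=\theta^3$. For $0\le j\le\lceil X/h\rceil$ set
\[
x_j=jh,\qquad r_j=\min\{r\ge h:\ \Phi(x_j+ir)\le1/32\}.
\]
Since $\Phi(x_j+ir)\le r^{-2}$, we have $r_j<6$.

\begin{lemma}[Correction lemma]\label{lem:corr}
There are a constant $A=A(\gamma)$ and a signed measure $\tau$ on $(0,2X]$ with
\[
\int d|\tau|=O(\theta),\qquad\int\frac{d|\tau|(x)}{x}=O(\theta^2),
\]
such that every entire function $g$ that is real on $\R$ satisfies
\[
\Big|\int g\psi\,d\Delta-\int g\,d\tau\Big|\le N^{-4}\max_j\ \max_{|w-x_j|\le Ar_j}|g(w)|.
\]
\end{lemma}
\begin{proof}
Let $U$ be the union of the open discs $|w-x_j|<r_j$, intersected with $\{\Re w<X\}$. It contains $[0,X)$. By Cauchy's formula,
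\begin{equation}\label{eq:cauchy}
\int g\psi\,d\Delta=\frac1{2\pi i}\oint_{\partial U}g(w)\,(1-w/X)\,G_\Delta(w)\,dw .
\end{equation}
An atom at $X$ contributes zero to both sides, because its pole cancels. We bound the integral of the weight $|(1-w/X)G_\Delta(w)|$ over the two parts of $\partial U$.

The part on the line $\Re w=X$ has length at most $12$. There $|w-X|\le|w-x|$ for all real $x$, so the weight is at most $2/X$. Its integral is $O(\theta^2)$.

The rest consists of arcs of total length $O(X/h)=O(\theta^{-5})$. Let $w$ be on an arc, let $x_l$ be the nearest center, and let $\varrho=\dist(w,[0,\infty))$. Then $|w-x_l|\ge r_l\ge h$. If $\Re w\le0$, then $\varrho=|w-x_l|$. Otherwise $|\Re w-x_l|\le h/2$, so $\varrho\ge\frac{\sqrt3}2|w-x_l|$. In both cases $\varrho\ge h/2$, and for all $s\ge0$,
\[
|x_l+ir_l-s|\le2|w-x_l|+|w-s|\le4|w-s|.
\]
Thus $\Phi(w)\le16\,\Phi(x_l+ir_l)\le1/2$. Move $w$ vertically away from the real axis by $\theta^{17}$. This does not increase $\Phi$, and it changes $G_\Delta$ by at most $2\theta^{17}/\varrho^2\le8\theta^{11}$. Lemma~\ref{lem:comp} applies at the new point. Hence the weight is $O(\theta^{11})$ on the arcs, and its integral over them is $O(\theta^6)$.

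We now replace $g(w)$ in \eqref{eq:cauchy} by an interpolant at positive nodes. Let $k=\lfloor\log(1/\theta)/\log(8e)\rfloor$. For $w\in\partial U$ take the least $j$ with $|w-x_j|\le r_j$. Let $y_0,\dots,y_k$ be equally spaced from $x_j+r_j/2$ to $x_j+r_j$, with Lagrange polynomials $L_0,\dots,L_k$. Then
\[
\sum_{l=0}^k|L_l(w)|\le\sum_{l=0}^k\frac{(4k)^k}{l!\,(k-l)!}\le(8e)^k\le\frac1\theta .
\]
Hermite's remainder formula on the circle $|w'-x_j|=Ar_j$ gives
\[
\Big|g(w)-\sum_lL_l(w)g(y_l)\Big|\le\frac A{A-1}\Big(\frac2{A-1}\Big)^{k+1}\max_{|w'-x_j|=Ar_j}|g(w')| .
\]
Since $k=\Omega(\log N)$, a large constant $A$ makes the prefactor at most $N^{-4}$.

After this replacement, the right side of \eqref{eq:cauchy} is the integral of $g$ against a complex measure on the nodes that does not depend on $g$. Let $\tau$ be its real part. The error bound follows because the total weight is less than one. Also $\int d|\tau|=\theta^{-1}O(\theta^2)$. Nodes used for the arcs are at least $h/2$, and nodes used for the vertical part are at least $X/2$. Therefore $\int d|\tau|/x=\theta^{-1}O(\theta^6/h+\theta^2/X)=O(\theta^2)$.
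\end{proof}

\subsection{Interpolation between random spectra}

\begin{lemma}[Confusability lemma]\label{lem:conf}
Let $p,q\in\Sd$. Suppose that $\sigma=\sigma_p$ and $\nu$ fit the same $\lambda$, and that $\emn{\sigma_q-\nu}\le\theta^{1/3}$. Then $p$ and $q$ are $(\lfloor N/C\rfloor,\theta^{1/4})$-confusable, for a constant $C=C(\gamma)$.
\end{lemma}
\begin{proof}
Suppose first that $d<\theta\sqrt N$. Then $\sigma$ and $\nu$ each put mass at most $\theta^{1/3}$ on $(0,\theta^{-2/3}]$. Lemma~\ref{lem:large} with $\alpha=\theta^{1/3}$ gives $\emn\Delta=O(\theta^{1/3}\log N)$. So $\|p-q\|_1\le\theta^{1/4}$, and the claim is immediate.

Now let $d\ge\theta\sqrt N$. Take $A$ and $\tau=\tau^+-\tau^-$ from Lemma~\ref{lem:corr}. Set $B=500(1+3A)^2$ and $N'=N/B$, and let $C\ge2B$.

\paragraph{The random spectra.}
Let $\vartheta=h^2\sum_j\delta_{x_j+h}$. It has mass $O(\theta)$, and $\int d\vartheta/x=O(h\log N)=O(\theta^2)$. Define the nonnegative measures
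\[
\xi_0=\sigma+\vartheta+\tau^-,\qquad \xi_1=(1-\psi)\sigma+\psi\nu+\vartheta+\tau^+,\qquad \xi_t=(1-t)\xi_0+t\xi_1 .
\]
For $0\le t\le1$ they have mass at most $3$ and agree with $\sigma$ on $(2X,\infty)$. Moreover $\xi_0-\xi_1=\psi\Delta-\tau$.

Form a random vector $v_t$ as follows. Include every $p_i$ with $\sqrt Np_i>2X$. For each atom $x\le2X$ of $\xi_t$, independently include a Poisson number of entries equal to $x/\sqrt N$, with mean
\[
(1-\sqrt\theta)\,\sqrt N\,\xi_t(\{x\})/x .
\]

There are at most $\sqrt N/X\le\theta d$ deterministic entries. Also $\sqrt N\int d\xi_t/x\le d+O(\theta^2\sqrt N)=d(1+O(\theta))$. The number of entries thus has mean at most $d(1-\sqrt\theta/2)$ and variance at most $d$. By Chebyshev's inequality it is at most $d$ with probability $1-o(1)$.

The variance of $M_{\sigma_{v_t}}(s)$ is at most $3\sqrt N/s$, and it is zero for $s\ge2X$. Hence
\[
\E\,\emn{\sigma_{v_t}-\xi_t}\le3\sqrt\theta+N^{-1/2}\int_0^{2X}\big(3\sqrt N/s\big)^{1/2}ds=O(\sqrt\theta).
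\]
We have $\emn{\xi_0-\sigma}=O(\theta)$, and $\emn{\xi_1-\nu}=O(\theta\log N)$ by Lemma~\ref{lem:large}. By Markov's inequality, $\|v_0-p\|_1$ and $\|v_1-q\|_1$ are at most $2\theta^{1/3}$ with probability $1-o(1)$. In that case both vectors have mass $1+o(1)$, and their normalizations are within $\theta^{1/4}$ of $p$ and $q$ respectively.

\paragraph{A test would separate the endpoints.}
Suppose a test on $n=\lfloor N/C\rfloor$ copies shows that $p$ and $q$ are not confusable. For a partition $\mu$ with at most $d$ rows and at least $n$ boxes, let $T(\mu)$ be its acceptance probability on the first $n$ registers of $\Pi_\mu/\operatorname{tr}\Pi_\mu$. Put $T(\mu)=0$ for all other $\mu$, and let
\[
\Psi(v)=\sum_\mu T(\mu)P_{N'v}(\mu).
\]
By (F1), the preceding paragraph and $n\le N'/2$,
\begin{equation}\label{eq:gap}
\E\Psi(v_0)-\E\Psi(v_1)\ge1/3-o(1).
\end{equation}

\paragraph{The continuation lemma applies along the path.}
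Call $v$ \emph{good} if $|v|\le4$ and $\Phi_{\sigma_v}(x_j+ir_j)\ge1/500$ for all $j$. We first show that $\Phi_{\xi_t}(x_j+ir_j)\ge1/192$.

If $r_j=h$, the atom of $\vartheta$ at $x_j+h$ contributes $1/2$. If $r_j>h$, then $\Phi_\sigma$ and $\Phi_\nu$ are both at least $1/32$ at $x_j+ir_j$. Each receives at least $1/64$ from $[x_j-8,x_j+8]$, since the remaining mass contributes at most $1/64$. Now $\xi_t\ge(1-t\psi)\sigma+t\psi\nu$, and one of the weights $1-t\psi$ and $t\psi$ is at least $1/3$ throughout this interval. This proves the bound.

Each random entry contributes at most $2X/(h^2\sqrt N)\le N^{-1/4}$ to $\Phi_{\sigma_{v_t}}(x_j+ir_j)$ and to $|v_t|$. Chernoff bounds and a union bound over $j$ show that $v_t$ is good with probability at least $1-N^{-2}$.

Consider the entire function
\[
g_v(w)=\frac{\Psi\big((w/\sqrt N,v)\big)-\Psi(v)}{w}.
\]
Let $v$ be good and $|w-x_j|\le3Ar_j$. For real $s$ we have $|w-s|\le(1+3A)|x_j+ir_j-s|$, so $\Phi_{\sigma_v}(w)\ge1/B$. With $a=N'v$ and $x=N'w/\sqrt N$, this says that
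\[
\sum_i\frac{a_i}{|x-a_i|^2}=B\,\Phi_{\sigma_v}(w)\ge1 .
\]
Since $|a|\le N$, Lemma~\ref{lem:cont} shows that the numerator of $g_v(w)$ is $O(N)$. If $x_j\ge2Ar_j$, then $|w|\ge Ar_j$ on the disc $|w-x_j|\le Ar_j$. Otherwise $|w|\ge Ar_j$ on the circle $|w-x_j|=3Ar_j$, and we use the maximum principle. Either way $|g_v|=O(N/h)\le N^2$ on the disc $|w-x_j|\le Ar_j$. Lemma~\ref{lem:corr} now gives
\[
\Big|\int g_v\,d(\xi_0-\xi_1)\Big|\le N^{-2}\qquad\text{for good }v.
\]
For arbitrary $v$, note that $P_{(x,a)}\ge e^{-x}P_a$ when $x\ge0$, so these laws are within total variation distance $x$. Hence $|g_v|\le\sqrt N$ on $(0,\infty)$, and the same integral is at most $3\sqrt N$ in absolute value.

\paragraph{Conclusion.}
If $J\sim\Poi(m)$ and $F$ is bounded, then $\frac d{dm}\E F(J)=\E[F(J+1)-F(J)]$. Applying this at each atom,
\[
\Big|\frac d{dt}\E\Psi(v_t)\Big|=(1-\sqrt\theta)\sqrt N\,\Big|\E\int g_{v_t}\,d(\xi_1-\xi_0)\Big|\le\sqrt N\big(N^{-2}+3\sqrt N\cdot N^{-2}\big)=o(1).
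\]
This contradicts \eqref{eq:gap}.
\end{proof}

\section{Optimal Copy Complexity for Unitarily Invariant Properties}\label{sec:final}

\begin{proof}[Proof of Theorems~\ref{thm:alg} and \ref{thm:ml}]
We count outcomes as in \cite{ADOS17}. By (F3), the diagrams with $\SW_p^N(\lambda)<\exp(-2N^{1-\gamma})$ have total probability at most
\[
\exp\big(3\sqrt N-2N^{1-\gamma}\big)\le\exp(-N^{1-\gamma}).
\]
For every other $\lambda$, the spectrum $p$ is likely, so $\sigma_p$ fits $\lambda$ by Lemma~\ref{lem:lin}. Since $\theta^{1/4}=N^{-c}$, Lemmas~\ref{lem:round} and \ref{lem:conf} give Theorem~\ref{thm:alg}.

For such a $\lambda$, every $\exp(-N^{1-\gamma})$-approximate SML spectrum $q$ is also likely. Hence $\sigma_q$ fits $\lambda$, and Lemma~\ref{lem:conf} with $\nu=\sigma_q$ gives Theorem~\ref{thm:ml}. We enlarge $C$ so that $N\ge C$ is large enough for all the estimates.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:univ}]
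Assume that $p$ and $q$ are $(\lfloor N/C\rfloor,N^{-c})$-confusable. Let $\omega=\omega_f(N^{-c})$, and suppose $\dist(f(p),f(q))>2\epsilon+2\omega$. Run an estimator for $f$ on $n_f(\epsilon)$ copies, and accept if its answer is within $\epsilon+\omega$ of $f(p)$. With probability at least $2/3$ this test accepts any spectrum within $N^{-c}$ of $p$, and rejects any spectrum within $N^{-c}$ of $q$. This is a contradiction.
\end{proof}

\appendix

\section{Characteristic Polynomial of a Diagram}\label{app:char}

In this appendix $a\in\R_{\ge0}^d$, and expectations are over $\mu\sim P_a$. Put
\[
\ell_j=\mu_j+d-j,\qquad\chi_\mu(y)=\prod_{j=1}^d(y-\ell_j),\qquad Q(w)=\prod_{i=1}^d(w-a_i).
\]
Let $V(x)=\prod_{i<j}(x_i-x_j)$ and $\pi_w(y)=e^{-w}w^y/y!$. The classical formulas $s_\mu(a)=\det(a_i^{\ell_j})/V(a)$ and $\dim(\mu)/|\mu|!=V(\ell)/\prod_j\ell_j!$ give, for distinct $a_i$,
\begin{equation}\label{eq:det}
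P_a(\mu)=\frac{V(\ell)}{V(a)}\det\big(\pi_{a_i}(\ell_j)\big)_{i,j}.
\end{equation}

The \emph{Poisson transform} of a polynomial is $(\PT\chi)(w)=\sum_{y\ge0}\pi_w(y)\chi(y)$. It sends $y(y-1)\cdots(y-k+1)$ to $w^k$, so it is a bijection on polynomials. Applied in every variable it fixes $V$, because $V$ is also the determinant of the matrix of falling factorials. Directly from the definition,
\begin{equation}\label{eq:rules}
\PT[y\chi(y-1)]=w\,\PT\chi,\qquad\PT[y\chi(y)]=(w+w\partial_w)\PT\chi .
\end{equation}

\begin{lemma}[Moment identities]\label{lem:mom}
Let $\chi=\E\chi_\mu$ and $D_\mu=\PT\chi_\mu$.
\begin{enumerate}
\item[(a)] $\PT\chi=Q$.
\item[(b)] All roots of $\chi$ are real. For $\Im y>0$, the function $H(y)=y\chi(y-1)/\chi(y)$ satisfies
\[
\frac{\Im H(y)}{\Im y}=\E\left|\frac{\chi_\mu(y)}{\chi(y)}\right|^2\ge1 .
\]
\item[(c)] For all $w\in\mathbb C$, $\ \E|D_\mu(w)|^2=\int_0^\infty e^{-t}\prod_i\big(|w-a_i|^2+ta_i\big)\,dt$.
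\end{enumerate}
\end{lemma}
\begin{proof}
Suppose the $a_i$ are distinct, and let $Y_i\sim\Poi(a_i)$ be independent. Expanding the determinant in \eqref{eq:det} gives $\E g(\ell)=\E[g(Y)V(Y)]/V(a)$ for every symmetric polynomial $g$. Thus
\[
\chi(y)=\frac{\E V(y,Y)}{V(a)},\qquad (y-y')\,\E[\chi_\mu(y)\chi_\mu(y')]=\frac{\E V(y,y',Y)}{V(a)}.
\]
Transforming in $y$ and $y'$ gives (a), and also
\begin{equation}\label{eq:two}
(\PT\otimes\PT)\big[(y-y')\,\E[\chi_\mu(y)\chi_\mu(y')]\big]=(w-w')Q(w)Q(w').
\end{equation}
Both identities extend to all $a$ by continuity.

By the first rule in \eqref{eq:rules}, the right side of \eqref{eq:two} is the transform of $y\chi(y-1)\chi(y')-\chi(y)\,y'\chi(y'-1)$. Taking $y'=\bar y$ gives
\[
\Im y\cdot\E|\chi_\mu(y)|^2=\Im\big(y\chi(y-1)\overline{\chi(y)}\big).
\]
The left side is nonzero off the real axis, so $\chi$ has no roots there. Divide by $|\chi(y)|^2$ and use Jensen's inequality to obtain (b).

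By the second rule, the polynomial $J(w,w')=\E[D_\mu(w)D_\mu(w')]$ solves
\[
(w-w'+w\partial_w-w'\partial_{w'})J=(w-w')Q(w)Q(w').
\]
The operator on the left is injective on polynomials, as one sees from the terms of highest degree. On a polynomial in $s=w+w'$ and $ww'$, it acts as $(w-w')(1+\partial_s)$. Write $Q(w)Q(w')=R(s)$, where $R(s)=\prod_i(ww'-a_is+a_i^2)$. Then $\int_0^\infty e^{-t}R(s-t)\,dt$ is a polynomial solution, so it equals $J$. Setting $w'=\bar w$ gives (c).
\end{proof}

\section{Linearization Lemma}\label{app:lin}

\begin{proof}[Proof of Lemma~\ref{lem:lin}]
Use the notation of Appendix~\ref{app:char} with $a=Np$. For $z\in\Gamma$, let $y=\sqrt Nz+d$ and $\eta=\Im y\ge1$. Put $H_\mu(y)=y\chi_\mu(y-1)/\chi_\mu(y)$, so that $H_\lambda(y)=\sqrt NW_\lambda(z)$. We show that $H$ nearly satisfies the required equation, and then that $H_\lambda$ is close to $H$.

\paragraph{An equation for $H$.}
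Let $Q_i$, $\chi^{(i)}$ and $H^{(i)}$ be the functions $Q$, $\chi$ and $H$ for the vector $a$ with its $i$th entry deleted. We have $Q=(w-a_i)Q_i$ and $wQ'=dQ+\sum_ia_iQ_i$. By \eqref{eq:rules} and Lemma~\ref{lem:mom}(a), these identities become
\[
\chi=(H^{(i)}-a_i)\chi^{(i)},\qquad y\chi(y)-y\chi(y-1)=d\chi(y)+\sum_ia_i\chi^{(i)}(y).
\]
Dividing the second by $\chi(y)$ gives
\begin{equation}\label{eq:cavity}
y-d=H(y)+\sum_i\frac{a_i}{H^{(i)}(y)-a_i}.
\end{equation}
The first gives $H^{(i)}(y)/H(y)=(H^{(i)}(y)-a_i)/(H^{(i)}(y-1)-a_i)$. By Lemma~\ref{lem:mom}(b), $H^{(i)}-a_i$ maps the upper half-plane to itself. The Schwarz--Pick lemma bounds its logarithmic derivative by $1/\eta$ at height $\eta$. Hence $|H^{(i)}/H-1|\le2/\eta$. Since $\Im H$ and $\Im H^{(i)}$ are at least $\eta$, \eqref{eq:cavity} yields
\begin{equation}\label{eq:approx}
|H-(y-d)|\le\frac N\eta,\qquad\Big|H+\sum_i\frac{a_i}{H-a_i}-(y-d)\Big|\le\frac{2N|H|}{\eta^3}.
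\end{equation}

\paragraph{Comparing $\log H$ with $\E\log H_\mu$.}
All roots involved are real, so we define logarithms in the upper half-plane as sums of principal logarithms of linear factors. Let $L=\E\log\chi_\mu-\log\chi$. The sum of the roots of $\chi$ is $\E\sum_j\ell_j$, the $\ell_j$ have all moments, and for real $\ell$,
\[
|\log(1-\ell/y)+\ell/y|\le\ell^2(1+|\ell|/\Im y)/|y|^2 .
\]
So for fixed $a$, the function $L$ decays like $|y|^{-2}$ in every half-plane $\Im y\ge\eta'>0$. Its integral along the line $\Im y=\eta'$ is therefore zero. On this line, Jensen's inequality and Lemma~\ref{lem:mom}(b) give
\[
\Re L\le\frac12\log\frac{\Im H}{\eta'}\le\frac{\Im H-\eta'}{2\eta'}.
\]
By \eqref{eq:cavity}, $H-(y-d)$ is a rational function with real poles and leading term $-N/y$ at infinity. Thus the nonnegative function $\Im H-\eta'$ has integral $\pi N$ along the line. It follows that $\int|\Re L|\le\pi N/\eta'$. Take $\eta'=\eta/2$. The Schwarz integral formula $L(y)=\frac1{\pi i}\int_{\Im s=\eta'}\frac{\Re L(s)}{s-y}\,ds$ then gives $|L'|\le8N/\eta^3$ at height $\eta$. Hence
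\begin{equation}\label{eq:meanlog}
|\E\log H_\mu(y)-\log H(y)|=|L(y-1)-L(y)|\le8N/\eta^3 .
\end{equation}

\paragraph{Comparing $\log H_\lambda$ with $\E\log H_\mu$.}
Let $\|v\|_*=\max_k|v_1+\dots+v_k|$, and let $\bar\lambda$ be the mean of $\SW_p^N$. By (F2) and McDiarmid's inequality,
\[
\SW_p^N(\lambda)\le\exp\big(-2\|\lambda-\bar\lambda\|_*^2/N\big).
\]
Since $p$ is likely, $\|\lambda-\bar\lambda\|_*\le2N^{1-\gamma/2}$. Next, couple words of lengths $N$ and $\Poi(N)$ so that one is a prefix of the other. McDiarmid's inequality and a union bound over $k\le N$ give $\E\|\mu-\bar\lambda\|_*=O(\sqrt{N\log N})$. So $\E\|\lambda-\mu\|_*=O(N^{1-\gamma/2})$.

We have $\log H_\mu(y)=\log y+\sum_jg(\ell_j)$, where $g(s)=\log(y-1-s)-\log(y-s)$. From $g'(s)=-\int_0^1(y-t-s)^{-2}dt$ we get $|g'|\le\eta^{-2}$ and $\int_\R|g''|\le4\eta^{-2}$. Along the segment from $\mu$ to $\lambda$, the coordinates $\ell_j$ remain decreasing in $j$. Summation by parts therefore gives $|\sum_jg'(\ell_j)(\lambda_j-\mu_j)|\le5\|\lambda-\mu\|_*/\eta^2$ at each point of the segment. Integrating and taking expectations,
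\begin{equation}\label{eq:lip}
|\log H_\lambda(y)-\E\log H_\mu(y)|=O(N^{1-\gamma/2}/\eta^2).
\end{equation}

\paragraph{Combining the bounds.}
We have $\eta\ge\kappa\sqrt N\br z/4$ and $N^{-1/2}\le N^{-\gamma/2}=\kappa^{25}$. By \eqref{eq:meanlog} and \eqref{eq:lip}, $|H_\lambda/H-1|=O(\kappa^{22}/\br z^2)$. By \eqref{eq:approx}, $|H|=O(\sqrt N\br z/\kappa)$. Writing $w=H/\sqrt N$, we obtain the claimed bound on $|W_\lambda(z)|$, together with
\[
|W_\lambda(z)-w|=O(\kappa^{21}/\br z),\qquad|K_{\sigma_p}(w)-z|=O(\kappa^{21}/\br z).
\]
Both $w$ and $W_\lambda(z)$ have imaginary part at least $\kappa/4$. In that half-plane $K_{\sigma_p}$ is $O(\kappa^{-2})$-Lipschitz by \eqref{eq:K}. Hence $|K_{\sigma_p}(W_\lambda(z))-z|=O(\kappa^{19}/\br z)\le\kappa^4/\br z$.
\end{proof}

\section{Continuation Lemma}\label{app:cont}

\begin{proof}[Proof of Lemma~\ref{lem:cont}]
Use the notation of Appendix~\ref{app:char}, with $d$ now the length of $a$. Put $\phi=1-2/N$. The set where $\sum_ia_i/|x-a_i|^2>\phi$, including the points $a_i$, is bounded and open. By the maximum principle it suffices to treat $x$ with
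\[
\sum_i\frac{a_i}{|x-a_i|^2}=\phi .
\]
Such an $x$ is within $\sqrt{2N}$ of some $a_i$, so $|x|\le2N$. The case $x=0$ is trivial, so assume $x\ne0$.

Apply \eqref{eq:det} to $(x,a)$, and expand the determinant along the row of $x$. Each term selects one of the $d+1$ coordinates, say $y$. The other $d$ coordinates encode a partition $\mu$, and the term equals
\[
\pm\,\pi_x(y)\,\chi_\mu(y)\,P_a(\mu)/Q(x).
\]
This expansion extends to repeated $a_i$ by continuity. A pair $(y,\mu)$ arises from at most one partition. Define
\[
F_\mu(w)=w^{-d}e^wD_\mu(w)=\sum_{y\ge0}\frac{\chi_\mu(y)}{y!}\,w^{y-d}=:\sum_kc_k(\mu)w^k,\qquad F(w)=w^{-d}e^wQ(w).
\]
The triangle inequality then gives
\begin{equation}\label{eq:l1}
\sum_{\mu'}|P_{(x,a)}(\mu')|\le\frac1{|F(x)|}\,\E\sum_k|c_k(\mu)|\,|x|^k .
\end{equation}

We bound the coefficients using two circles. Let $\varrho\in\{1-1/N,\,1+1/N\}$ and $|w|^2=|x|^2/\varrho$. For $t\ge0$,
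\[
\frac{\varrho\,(|w-a_i|^2+ta_i)}{|x-a_i|^2}=1+\frac{a_i}{|x-a_i|^2}\Big(\varrho(t-2\Re w)+2\Re x+(\varrho-1)a_i\Big).
\]
These factors are nonnegative, and $|\varrho-1|a_i\le1$. By Lemma~\ref{lem:mom}(c) and $1+s\le e^s$,
\[
\frac{\E|F_\mu(w)|^2}{|F(x)|^2}\le\exp\big(2(1-\phi\varrho)\Re w-2(1-\phi)\Re x+1\big)\int_0^\infty e^{-(1-\phi\varrho)t}\,dt=O(N).
\]
The last step uses $1/N\le1-\phi\varrho\le3/N$ and $|w|,|x|\le3N$.

Parseval's identity on each circle now gives
\[
\sum_k\E|c_k(\mu)|^2\,|x|^{2k}\varrho^{-k}=O(N)\,|F(x)|^2 .
\]
Use $\varrho=1-1/N$ for $k\ge0$ and $\varrho=1+1/N$ for $k<0$. In each range $\sum_k\varrho^k=N$. By Cauchy--Schwarz, the right side of \eqref{eq:l1} is $O(N)$. Since $0\le T\le1$, the lemma follows.
\end{proof}

\end{document}
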